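\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hh}{\hat{h}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Norm}{\mathrm{Norm}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\im}{\mathrm{Im}}

\begin{document}
\title[]{The smallest canonical height on an elliptic curve and the Northcott property for regulators in rank $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that on an elliptic curve $E$ over a number field of bounded degree, every non-torsion rational point has canonical height at least of size $h(E)^{-1/2}$, where $h(E)$ is the height of the curve. The previous bound, $h(E)^{-7/8}$, was obtained by David in 1997. We also show that the regulator of a curve of rank $3$ is at least of size $h(E)^{1/7}$. Hence, over a given number field only finitely many elliptic curves of rank $3$ have regulator below a given bound, a property that Autissier, Hindry and Pazuki had proved for each rank $r\ge 4$. In both proofs, large and small exponents of the minimal discriminant are handled by different arguments.
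\end{abstract}

\maketitle

\section{Introduction} For an elliptic curve $E$ over a number field $K$ of degree $d$, let $\hh$ be the canonical height on $E(K)$ and put
$$
h(E)=\max\left\{1,\ h(j_E),\ \frac1d\log\Norm(\Delta_E)\right\}
$$
where $\Delta_E$ is the minimal discriminant ideal. Lang \cite[p.~92]{Lang} conjectured that there is $\kappa>0$ depending only on $K$ such that every non-torsion point $P\in E(K)$ satisfies
\begin{equation}\label{EqnLang}
\hh(P)\ge \kappa\cdot h(E).
\end{equation}
Silverman \cite{Silverman81} proved \eqref{EqnLang} with $\kappa$ depending also on the number of primes of split multiplicative reduction. Hindry and Silverman \cite{HS88} proved it with $\kappa$ depending on the Szpiro ratio instead, so that \eqref{EqnLang} follows from the $ABC$ conjecture. See \cite{David,Petsche} for a polynomial dependence on this ratio, and \cite{LooperYap,GaoGu} for recent work on abelian varieties.

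For arbitrary curves much less is known; it is an open problem whether $\hh(P)$ stays away from $0$, even when $K=\Q$. Masser's estimates \cite{Masser} give $\hh(P)\ge\kappa\cdot h(E)^{-3}$, and in 1997 David \cite{David} obtained
$$
\hh(P)\ge \kappa\cdot h(E)^{-7/8}.
$$
We are not aware of a better exponent in the literature. While we do not reach Lang's conjecture, we prove:

\begin{theorem}\label{Thm1} There is a constant $\kappa>0$ depending only on $d$ such that for every elliptic curve $E$ over $K$ and every non-torsion point $P\in E(K)$ we have
$$
\hh(P)\ge \kappa\cdot h(E)^{-1/2}.
$$
\end{theorem}

Let $\nu(E)$ be the largest exponent with which a prime of split multiplicative reduction appears in $\Delta_E$, and set $\nu(E)=1$ if there is no such prime. Theorem \ref{Thm1} comes from the following more precise estimate:

\begin{theorem}\label{Thm2} There is a constant $\kappa>0$ depending only on $d$ such that for every elliptic curve $E$ over $K$ and every non-torsion point $P\in E(K)$ we have
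$$
\hh(P)\ge \kappa\cdot\max\left\{\frac{h(E)}{\nu(E)^3},\ \frac{\nu(E)^3}{h(E)^2}\right\}.
$$
\end{theorem}

In particular, $\hh(P)\ge\kappa$ unless $\nu(E)$ lies between $h(E)^{1/3}$ and $h(E)^{2/3}$.

Our framework is the Fourier averaging method of Hindry and Silverman \cite{HS88,HS90}. Up to a bounded error, $\hh$ is the sum of an oscillating term, which comes from the components of the bad fibres and from the archimedean places, and a non-negative term, which essentially measures the denominator of the point. If one exponent of $\Delta_E$ is large, the pigeonhole principle at that prime gives the second bound in Theorem \ref{Thm2}. This part of the argument is standard.

The new part concerns small exponents, and there we keep track of the denominators instead of discarding them. Their average logarithmic size along the multiples $P,2P,\dots,LP$ essentially cannot decrease when $L$ is multiplied by an integer. For a point of very small height, this bounds the sum of the \emph{absolute values} of the oscillating term over the first multiples of $P$. These values are the Fourier coefficients of a probability measure on $\R/\Z$. When all the exponents are small this measure nearly misses the interval $(0,1/\nu(E))$, so its Fourier coefficients cannot be that small. We note that the divisibility of denominators along the multiples of a point was used by Elkies \cite{Elkies} in his study of small heights on elliptic surfaces.

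A related problem concerns several points at once. For $P_1,\dots,P_r\in E(K)$ let $\Reg(P_1,\dots,P_r)$ be the determinant of their Gram matrix for the quadratic form $\hh$. When the points form a basis of $E(K)$ modulo torsion, this is the regulator of $E$ over $K$. As Pazuki \cite{Pazuki} observed, Lang's conjecture implies the following statement.

\begin{conjecture}[Northcott property for regulators]\label{ConjNorthcott} Let $K$ be a number field, let $r\ge 1$ and let $B>0$. Up to isomorphism, only finitely many elliptic curves over $K$ have rank $r$ and regulator at most $B$.
\end{conjecture}

For linearly independent points $P_1,\dots,P_r\in E(K)$ the following unconditional results are known, with constants $\kappa>0$ depending only on $d$ and $r$:

\begin{itemize}
\item[(i)] (See \cite{David} by David.) If $r\ge 5$, then $\max_i\hh(P_i)$ is at least $\kappa$ times a positive power of $h(j_E)$.

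\item[(ii)] (See \cite{AHP} by Autissier, Hindry and Pazuki.) Writing $h=\max\{1,h(j_E)\}$, one has
$$
\Reg(P_1,\dots,P_r)\ge \kappa\cdot h^{(r-4)/3}(\log 3h)^{(2r+2)/3}
$$
when $E(K)$ has rank $r$. This gives the Northcott property for each $r\ge 4$.
\end{itemize}

We improve the exponent in (ii) for every $r$:

\begin{theorem}\label{Thm3} Let $r\ge 1$. There is a constant $\kappa>0$ depending only on $d$ and $r$ such that for every elliptic curve $E$ over $K$ and all linearly independent points $P_1,\dots,P_r\in E(K)$ we have
$$
\Reg(P_1,\dots,P_r)\ge \kappa\cdot h(E)^{(2r^2-r-12)/(4r+9)}.
$$
\end{theorem}

For $r=2,3,4$ the exponents are $-6/17$, $1/7$ and $16/25$, in place of $-2/3$, $-1/3$ and $0$. (For $r=1$, Theorem \ref{Thm1} is stronger.) The exponent is now positive for $r=3$, which settles that case of the conjecture:

\begin{corollary}\label{Coro4} Conjecture \ref{ConjNorthcott} holds for every $r\ge 3$. Furthermore, there is a constant $\kappa>0$ depending only on $d$ such that any three linearly independent points $P_1,P_2,P_3\in E(K)$ satisfy
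$$
\max_i\hh(P_i)\ge\kappa\cdot h(E)^{1/21}.
$$
\end{corollary}

The cases $r=1$ and $r=2$ of Conjecture \ref{ConjNorthcott} remain open.

In Theorem \ref{Thm3} the gain is on the side of the large exponents, where we replace the pigeonhole principle at one prime by a second moment estimate involving all of them. The same estimate gives a polynomial form of Silverman's theorem and, with Theorem \ref{Thm1}, a bound in which the height of the curve does not appear:

\begin{corollary}\label{Coro5} There is a constant $\kappa>0$ depending only on $d$ such that if $E$ has $s$ primes of split multiplicative reduction, then every non-torsion point $P\in E(K)$ satisfies
$$
\hh(P)\ge \kappa\cdot\frac{h(E)}{(s+1)^{8/3}}\qquad\mbox{and}\qquad \hh(P)\ge \frac{\kappa}{(s+1)^{8/9}}.
$$
\end{corollary}

All the constants in these results are effectively computable. We have made no attempt to optimize them.

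\section{Preliminaries}

From now on $E$ is an elliptic curve over a number field $K$ of degree $d$. The constants implied by $\ll$ and $\gg$ depend only on $d$ and on the number $r$ of points under consideration, and the same applies to the expression ``large enough''. Those implied by $O(-)$ and $\asymp$ are absolute. We write $\ee(t)=e^{2\pi i t}$ and $\log^+t=\log\max\{1,t\}$.

\subsection{Formulas coming from local heights} We normalize the canonical height by $\hh(P)=\frac12\lim_n n^{-2}h(x(nP))$. For a place $v$ of $K$, let $|-|_v$ be the absolute value extending the usual real or $p$-adic one on $\Q$, and let $n_v=[K_v:\Q_v]/d$. To each place we attach a number $\ell_v\ge 0$, a group morphism $t_v:E(K)\to\R/\Z$, and a distance to the origin $\|-\|_v$, as follows.

If $v$ is non-archimedean, fix a minimal Weierstrass equation over $K_v$ with discriminant $\Delta_v$ and put
$$
\ell_v=-\log|\Delta_v|_v,\qquad \|Q\|_v=\min\{1,|x(Q)|_v^{-1/2}\},\qquad \|O\|_v=0.
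$$
The filtration of the formal group gives $\|Q+Q'\|_v\le\max\{\|Q\|_v,\|Q'\|_v\}$. If the reduction is split multiplicative, write $\nu_v=\ord_v(\Delta_v)$ and use Tate's uniformization $E(K_v)\simeq K_v^\times/q_v^{\Z}$ to define $t_v(Q)=\ord_v(u)/\nu_v \bmod \Z$, where $u$ represents $Q$. For all other reduction types put $t_v=0$.

If $v$ is archimedean, identify $E(\overline{K}_v)$ with $\C/(\Z+\tau_v\Z)$, where $\tau_v$ is in the standard fundamental domain. Put $\ell_v=2\pi\, \im(\tau_v)$ and $t_v(Q)=\im(z)/\im(\tau_v)\bmod\Z$, where $z$ represents $Q$. Let $\|Q\|_v$ be the least value of $|z|$ among these representatives. Then $\|Q+Q'\|_v\le \|Q\|_v+\|Q'\|_v$.

Let us define
$$
H=\frac1{12}\sum_v n_v\ell_v.
$$
At the archimedean places we have $\ell_v\ge\pi\sqrt3$ and $\ell_v=\log^+|j_E|_v+O(1)$. At the other places $\ell_v\ge\log^+|j_E|_v$, and their total contribution to $12H$ is $\frac1d\log\Norm(\Delta_E)$. Hence
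\begin{equation}\label{EqnHh}
H\asymp h(E),
\end{equation}
and it is enough to prove our bounds with $H$ in place of $h(E)$.

Let $V$ be the set formed by the archimedean places, the places of split multiplicative reduction, and one more symbol $0$ which stands for all the remaining places. For a place $v\in V$ put $\mu_v=n_v\ell_v/(12H)$, and define $\mu_0\ge0$ by the condition $\sum_{v\in V}\mu_v=1$. We set $t_0=0$ and $\nu_0=1$. Let $V_f\subseteq V$ be the complement of the archimedean places, so that $0\in V_f$, and let $\mu_\infty$ be the sum of $\mu_v$ over the archimedean places.

For $v\in V_f$ the morphism $t_v$ takes values in $\nu_v^{-1}\Z/\Z$. At a place of split multiplicative reduction we have $n_v\ell_v\ge \nu_v(\log 2)/d$, which gives
\begin{equation}\label{EqnWeight}
\nu_v\le 18dH\mu_v\qquad\mbox{ for } v\in V_f-\{0\}.
\end{equation}

Let $b:\R/\Z\to\R$ be given by $b(t)=6t^2-6t+1$ for $0\le t\le 1$. We consider the functions
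$$
F(Q)=\sum_{v\in V}\mu_v\, b(t_v(Q))\qquad\mbox{and}\qquad I(Q)=\sum_v n_v\log^+\frac1{\|Q\|_v},
$$
where the second sum is over all places and $Q\ne O$. Note that $F$ is even, $F(O)=1$, and $I\ge0$. Finally, let $\Lambda=12E(K)$.

\begin{lemma}[Decomposition of the height]\label{LemmaDecomp} There is an absolute constant $C\ge1$ such that for all $Q\in\Lambda-\{O\}$ we have
$$
\left|\hh(Q)-H\cdot F(Q)-I(Q)\right|\le C.
$$
\end{lemma}
\begin{proof} We have $\hh=\sum_vn_v\lambda_v$ where $\lambda_v$ are the N\'eron local heights, normalized as in Chapter VI of \cite{SilvermanAT}. It suffices to check that
\begin{equation}\label{EqnLocal}
\lambda_v(Q)=\frac{\ell_v}{12}\, b(t_v(Q))+\log^+\frac1{\|Q\|_v}
\end{equation}
for non-archimedean $v$, and that the same holds up to $O(1)$ for archimedean $v$.

Let $v$ be non-archimedean. If $Q$ has non-singular reduction, then $t_v(Q)=0$ and \eqref{EqnLocal} is Theorem VI.4.1 in \cite{SilvermanAT}. This covers all the places which are not split multiplicative, because there the points with non-singular reduction have index at most $4$ in $E(K_v)$, and $Q\in\Lambda$. If $v$ is split multiplicative and $Q$ has singular reduction, then $\|Q\|_v=1$ and \eqref{EqnLocal} is Theorem VI.4.2 in \cite{SilvermanAT}.

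Let $v$ be archimedean. Both sides of \eqref{EqnLocal} are even, so we may assume that $Q$ has a representative $z$ with $|\mathrm{Re}(z)|\le1/2$ and $0\le\im(z)\le\im(\tau_v)/2$. With $u=\ee(z)$ and $q=\ee(\tau_v)$, Theorem VI.3.4 in \cite{SilvermanAT} reads
$$
\lambda_v(Q)=\frac{\ell_v}{12}\, b(t_v(Q))-\log|1-u|-\sum_{n\ge1}\log\left|(1-q^nu)(1-q^nu^{-1})\right|.
$$
The series is $O(1)$ since $|q^nu^{\pm1}|\le|q|^{n-1/2}$ and $|q|\le e^{-\pi\sqrt3}$. Moreover $|1-u|\asymp\min\{1,|z|\}$. Every other representative of $Q$ has absolute value at least $\sqrt3/4$, so $\min\{1,|z|\}\asymp\min\{1,\|Q\|_v\}$ and the claim follows.
\end{proof}

\subsection{Bounds coming from Fourier averaging} The Fourier series of $b$ gives
\begin{equation}\label{EqnFourier}
F(Q)=\sum_{v\in V}\sum_{k\ne0}c_{v,k}\,\ee(kt_v(Q)),\qquad c_{v,k}=\frac{3\mu_v}{\pi^2k^2},\qquad \sum_{k\ne 0}c_{v,k}=\mu_v.
\end{equation}
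Thus $F$ is a positive definite function on $E(K)$. In particular, for a finite set $S\subseteq E(K)$ we have
\begin{equation}\label{EqnEnergy}
\sum_{Q,Q'\in S}F(Q-Q')=\sum_{v\in V}\sum_{k\ne0}c_{v,k}\left|\sum_{Q\in S}\ee(kt_v(Q))\right|^2,
\end{equation}
and each $v\in V$ makes a non-negative contribution to this sum.

Let us say that a pair of positive numbers $(\eta,M)$ is \emph{admissible} if the following holds: every finite set $S\subseteq\Lambda$ with $F(Q-Q')\le\eta$ for all distinct $Q,Q'\in S$ has at most $M$ elements. The two arguments in the next lemma go back to Hindry and Silverman \cite{HS88,HS90}; see \cite{David,AHP} for the idea of playing such bounds against each other.

\begin{lemma}[Two admissible pairs]\label{LemmaPairs} We have the following:
\begin{itemize}
\item[(i)] If $v\in V$ and $\mu_v>0$, then $(\mu_v/4,\ 48/\mu_v)$ is admissible.
\item[(ii)] If $0<\gamma\le\sum_{v\in V_f}\mu_v/\nu_v^2$, then $(\gamma/2,\ 2/\gamma)$ is admissible.
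\end{itemize}
\end{lemma}
\begin{proof} Let $S$ be a non-empty set as in the definition. For (i), choose $S'\subseteq S$ with $m\ge\#S/12$ elements whose images under $t_v$ lie in an arc of length $1/12$. Then $b(t_v(Q-Q'))\ge1/2$ for all $Q,Q'\in S'$. Keeping only the contribution of $v$ in \eqref{EqnEnergy} for $S'$, we get $\mu_vm^2/2\le m+\mu_vm^2/4$. Hence $m\le4/\mu_v$.

For (ii), let $m=\#S$ and keep in \eqref{EqnEnergy} only the terms with $v\in V_f$ and $\nu_v\mid k$. For them the inner sum equals $m$, and their coefficients add up to $\sum_{v\in V_f}\mu_v/\nu_v^2$. Thus $\gamma m^2\le m+\gamma m^2/2$.
\end{proof}

\subsection{Bounds coming from geometry of numbers} Here and in what follows, $P_1,\dots,P_r$ are linearly independent points of $E(K)$. Note that $\Reg(P)=\hh(P)$ when $r=1$.

\begin{lemma}[From admissible pairs to regulators]\label{LemmaTransfer} If $(\eta,M)$ is admissible and $H\eta\ge 2C$, then
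$$
\Reg(P_1,\dots,P_r)\gg\frac{(H\eta)^r}{M^2}.
$$
\end{lemma}
\begin{proof} The points $12P_i$ generate a lattice of covolume $12^r\Reg(P_1,\dots,P_r)^{1/2}$ in a Euclidean space of dimension $r$ with norm $\hh^{1/2}$. Averaging over translates, we find a ball of radius $(H\eta/8)^{1/2}$ whose set $S$ of lattice points satisfies
$$
\#S\gg (H\eta)^{r/2}\,\Reg(P_1,\dots,P_r)^{-1/2}.
$$
For distinct $Q,Q'\in S$, Lemma \ref{LemmaDecomp} gives $H\cdot F(Q-Q')\le\hh(Q-Q')+C\le H\eta$. Therefore $\#S\le M$.
\end{proof}

The next observation allows us to assume that $H$ is large.

\begin{lemma}[Curves of bounded height]\label{LemmaBounded} Let $B>0$. There is $\kappa>0$ depending only on $d$, $r$ and $B$ such that $\Reg(P_1,\dots,P_r)\ge\kappa$ whenever $H\le B$.
\end{lemma}
\begin{proof} By \eqref{EqnHh} and Northcott's theorem there are finitely many possibilities for $j=j_E$. For each of them fix an elliptic curve $E_j$ over $\Q(j)$ with this invariant. The curve $E$ becomes isomorphic to $E_j$ over an extension of $K$ of degree at most $6$. So a non-torsion point of $E(K)$ gives a non-torsion point of $E_j$ of degree at most $6d$ with the same canonical height. By Northcott's theorem again, these heights have a positive lower bound. This proves the case $r=1$, and the general case follows from Minkowski's theorem on the shortest vector of a lattice.
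\end{proof}

\section{The smallest canonical height}

We begin with the behavior of $I$ along the multiples of a point.

\begin{lemma}\label{LemmaMonotone} Let $Q\in E(K)$ be a non-torsion point and let $A,L$ be positive integers. Then
$$
\sum_{n=1}^{L}I(nQ)\le\frac1A\sum_{n=1}^{AL}I(nQ)+L\log A.
$$
\end{lemma}
\begin{proof} Fix a place $v$. Put $a=A$ if $v$ is archimedean and $a=1$ otherwise. For $y>0$ consider the sets
$$
X_y=\{1\le n\le L:\|nQ\|_v\le e^{-y}\},\qquad Y_y=\{1\le n\le AL:\|nQ\|_v\le ae^{-y}\}.
$$
Suppose that $X_y$ is non-empty and let $n_0$ be its largest element. The integers $jn_0+n$ with $0\le j<A$ and $n\in X_y$ are pairwise distinct, because $1\le n\le n_0$. Each one is a sum of at most $A$ elements of $X_y$, so it belongs to $Y_y$ by the triangle inequality, which is ultrametric when $v$ is non-archimedean. Hence $\#Y_y\ge A\cdot\#X_y$ for all $y>0$. Integrating with respect to $y$ we find
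$$
A\sum_{n=1}^L\log^+\frac1{\|nQ\|_v}\le\sum_{n=1}^{AL}\log^+\frac{a}{\|nQ\|_v}\le AL\log a+\sum_{n=1}^{AL}\log^+\frac1{\|nQ\|_v}.
$$
Now multiply by $n_v/A$ and add over $v$, recalling that the archimedean $n_v$ add up to $1$.
\end{proof}

On its own, positivity bounds the sum in the next lemma by a constant when $\hh(Q)$ is very small. Lemma \ref{LemmaMonotone} allows us to make that constant as small as we wish.

\begin{lemma}\label{LemmaUpper} Let $Q\in\Lambda$ be a non-torsion point and let $A,L$ be positive integers. Then
$$
\sum_{n=1}^L|F(nQ)|\le\frac1A+\frac{17A^2L^3\hh(Q)+(5C+\log A)L}{H}.
$$
\end{lemma}
\begin{proof} Let $N=2AL$. From \eqref{EqnEnergy} with $S=\{Q,2Q,\dots,NQ\}$ we get
$$
\sum_{n=1}^N\left(1-\frac nN\right)F(nQ)\ge-\frac12.
$$
By Lemma \ref{LemmaDecomp} we have $0\le I(nQ)\le n^2\hh(Q)-H\cdot F(nQ)+C$, and therefore
$$
\frac12\sum_{n=1}^{AL}I(nQ)\le\sum_{n=1}^N\left(1-\frac nN\right)I(nQ)\le N^3\hh(Q)+\frac H2+CN.
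$$
Lemma \ref{LemmaMonotone} now yields
$$
\sum_{n=1}^LI(nQ)\le\frac HA+16A^2L^3\hh(Q)+(4C+\log A)L.
$$
To conclude, add over $1\le n\le L$ the inequality $H\cdot|F(nQ)|\le n^2\hh(Q)+I(nQ)+C$, which also comes from Lemma \ref{LemmaDecomp}.
\end{proof}

In the opposite direction, small exponents prevent this sum from being small.

\begin{lemma}\label{LemmaLower} Write $\nu=\nu(E)$ and suppose that $\mu_\infty\le1/(32\nu)$. Then for every $Q\in E(K)$ we have
$$
\sum_{n=1}^{4\nu}|F(nQ)|\ge\frac18.
$$
\end{lemma}
\begin{proof} We use a test function of the kind familiar from linear programming bounds. Let $J=2\nu$ and consider the trigonometric polynomials
$$
T(y)=\sum_{|j|<J}(J-|j|)\ee(jy),\qquad g(y)=\left(\frac4{\nu^2}-|1-\ee(y)|^2\right)|T(y)|^2=\sum_{|n|<4\nu}g_n\ee(ny).
$$
Since $|1-\ee(y)|\ge4\,\mathrm{dist}(y,\Z)$, we have
\begin{equation}\label{EqnSign}
g(y)\le0\qquad\mbox{whenever }\ \mathrm{dist}(y,\Z)\ge\frac1{2\nu}.
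\end{equation}
The polynomial $(1-\ee(y))T(y)$ has exactly $2J$ non-zero coefficients, all equal to $\pm1$. So Parseval's identity gives
$$
\alpha:=\frac4{\nu^2}\int_0^1|T(y)|^2dy\ge\frac4{\nu^2}\cdot\frac{2J^3}3=\frac{32J}{3},\qquad \beta:=\int_0^1|1-\ee(y)|^2|T(y)|^2dy=2J.
$$
In particular $3\beta\le\alpha$, from which we deduce
\begin{equation}\label{EqnCoeff}
g_0=\alpha-\beta>0,\qquad |g_n|\le\alpha+\beta\le2g_0,\qquad \max_y|g(y)|\le16\nu g_0.
\end{equation}

Let us estimate in two ways the real number
$$
\Sigma=\sum_{v\in V}\sum_{k\ne0}c_{v,k}\, g\left(kt_v(Q)-\frac1{2\nu}\right).
$$
Expanding $g$ and using \eqref{EqnFourier} and \eqref{EqnCoeff}, we get
$$
\Sigma=\sum_{|n|<4\nu}g_n\,\ee\left(-\frac n{2\nu}\right)F(nQ)\ge g_0-4g_0\sum_{n=1}^{4\nu}|F(nQ)|.
$$
On the other hand, if $v\in V_f$ then $kt_v(Q)\in\nu_v^{-1}\Z/\Z$ with $\nu_v\le\nu$. Such a point of $\R/\Z$ is either $0$ or at distance at least $1/\nu$ from $0$. In both cases it is at distance at least $1/(2\nu)$ from the point $1/(2\nu)$. By \eqref{EqnSign}, only the archimedean places can make a positive contribution to $\Sigma$, and so
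$$
\Sigma\le16\nu g_0\cdot\mu_\infty\le\frac{g_0}2.
$$
Comparing the two estimates proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}] Write $\nu=\nu(E)$. By \eqref{EqnWeight} we have $1\le \nu\ll H$, so Lemma \ref{LemmaBounded} allows us to assume that $H$ is large enough. Item (i) of Lemma \ref{LemmaPairs} and Lemma \ref{LemmaTransfer} with $r=1$ give
\begin{equation}\label{EqnHeavy}
\hh(P)\gg H\mu_v^3\qquad\mbox{for every } v\in V\mbox{ with }H\mu_v\ge8C.
\end{equation}

Suppose first that $\nu\ge\sqrt H$. Then $\nu>1$, so there is a place $v$ of split multiplicative reduction with $\nu_v=\nu$. By \eqref{EqnWeight} we have $H\mu_v\ge\nu/(18d)\ge8C$, and \eqref{EqnHeavy} gives
$$
\hh(P)\gg\frac{\nu^3}{H^2}\ge\frac H{\nu^3}.
$$

From now on suppose that $\nu<\sqrt H$. In this range $H/\nu^3\ge\nu^3/H^2$, so we only need to prove $\hh(P)\gg H/\nu^3$. If $\mu_\infty>1/(32\nu)$, then some archimedean place has $\mu_v>1/(32d\nu)$. It satisfies $H\mu_v>\sqrt H/(32d)\ge8C$, and the required bound follows from \eqref{EqnHeavy}.

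It remains to consider the case $\mu_\infty\le1/(32\nu)$. Let $Q=12P$. Lemma \ref{LemmaLower}, together with Lemma \ref{LemmaUpper} for $A=16$ and $L=4\nu$, gives
$$
\frac18\le\frac1{16}+17\cdot16^2\cdot\frac{(4\nu)^3\hh(Q)}{H}+(5C+\log16)\frac{4\nu}H.
$$
Since $\nu<\sqrt H$ and $H$ is large enough, the last term is at most $1/32$. Therefore
$$
144\,\hh(P)=\hh(Q)\gg\frac H{\nu^3},
$$
and the theorem follows from \eqref{EqnHh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}] The two quantities inside the maximum in Theorem \ref{Thm2} have product $1/h(E)$. Hence one of them is at least $h(E)^{-1/2}$.
\end{proof}

\section{Regulators, the case of large exponents}

For several points, the relevant measure of the size of the exponents is
$$
\rho=\sum_{v\in V}\mu_v^2.
$$
If $E$ has $s$ primes of split multiplicative reduction, then $\#V\le s+d+1$, and $s\le18dH$ by \eqref{EqnWeight}. So the Cauchy--Schwarz inequality gives
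\begin{equation}\label{EqnRho}
1\ge\rho\ge\frac1{s+d+1}\gg\frac1H.
\end{equation}

When the weights $\mu_v$ are all of the same size, item (i) of Lemma \ref{LemmaPairs} gives an admissible pair of size $(\rho,1/\rho)$. The next lemma replaces the first entry by $\rho^{2/3}$. The same threshold is known in coding theory for codes just outside the Plotkin range, see \cite{Tietavainen}.

\begin{lemma}\label{LemmaMoment} The pair $\left((\rho/20)^{2/3},\ 30/\rho\right)$ is admissible.
\end{lemma}
\begin{proof} Write $\eta=(\rho/20)^{2/3}<1$. Let $S\subseteq\Lambda$ be a set of $m\ge1$ points with $F(Q-Q')\le\eta$ for all distinct $Q,Q'\in S$. We will bound
$$
U=\sum_{Q,Q'\in S}F(Q-Q')^2
$$
from both sides. Multiplying \eqref{EqnFourier} by its complex conjugate we find
$$
U=\sum_{v,k}\sum_{w,l}c_{v,k}c_{w,l}\left|\sum_{Q\in S}\ee\left(kt_v(Q)-lt_w(Q)\right)\right|^2.
$$
The terms with $(v,k)=(w,l)$ already give
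\begin{equation}\label{EqnUlower}
U\ge m^2\sum_{v,k}c_{v,k}^2=m^2\rho\cdot\frac9{\pi^4}\cdot2\zeta(4)=\frac{\rho m^2}5.
\end{equation}

For the upper bound we must control the negative values of $F$. Put $a(Q,Q')=\max\{0,-F(Q-Q')\}$, and for $Q\in S$ write
$$
x_Q=\sum_{Q'\in S}a(Q,Q'),\qquad y_Q=\sum_{Q'\in S}a(Q,Q')^2.
$$
The sum \eqref{EqnEnergy} is non-negative, and its positive terms $F(Q-Q')$ add up to at most $m+\eta m^2$. Hence
\begin{equation}\label{EqnL1}
\sum_{Q\in S}x_Q\le m+\eta m^2.
\end{equation}
As $F$ is real and positive definite with $F(O)=1$, there are unit vectors $u_Q$ in a Euclidean space with $u_Q\cdot u_{Q'}=F(Q-Q')$ for all $Q,Q'\in S$. Fix $Q$ and let $z=\sum_{Q'}a(Q,Q')u_{Q'}$. Then $z\cdot u_Q=-y_Q$. Since the coefficients $a(Q,Q')$ are non-negative, we obtain
$$
y_Q^2\le z\cdot z\le y_Q+\eta x_Q^2,
$$
which implies $y_Q\le1+\sqrt\eta\,x_Q$. Adding over $Q$ and using \eqref{EqnL1}, we see that the negative values of $F$ contribute to $U$ at most
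$$
\sum_{Q\in S}y_Q\le m+\sqrt\eta\,(m+\eta m^2)\le2m+\eta^{3/2}m^2.
$$
The positive values contribute at most $m+\eta^2m^2$. Altogether,
$$
U\le3m+2\eta^{3/2}m^2=3m+\frac{\rho m^2}{10}.
$$
In view of \eqref{EqnUlower}, this gives $m\le30/\rho$.
\end{proof}

\begin{lemma}\label{LemmaLarge} We have $\Reg(P_1,\dots,P_r)\gg H^r\rho^{2r/3+2}$.
\end{lemma}
\begin{proof} By Lemma \ref{LemmaBounded} we may assume that $H$ is large enough. From \eqref{EqnRho} we get $H\rho^{2/3}\gg H^{1/3}$, so Lemma \ref{LemmaTransfer} applies to the pair given by Lemma \ref{LemmaMoment}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Coro5}] Lemma \ref{LemmaLarge} with $r=1$, together with \eqref{EqnRho} and \eqref{EqnHh}, gives the first bound. Combining it with Theorem \ref{Thm1} we get
$$
\hh(P)^3\gg\frac{h(E)}{(s+1)^{8/3}}\cdot\frac1{h(E)},
$$
which is the second one.
\end{proof}

\section{Regulators, the case of small exponents}

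\begin{lemma}\label{LemmaSmall} Let $1\le X\le H^{1/3}$ and suppose that $\rho\le X/H$. Then
$$
\Reg(P_1,\dots,P_r)\gg H^rX^{-2r-4}.
$$
\end{lemma}
\begin{proof} Once more we may assume that $H$ is large enough. There are at most $d$ archimedean places, so $\mu_\infty^2\le d\rho\le dH^{-2/3}$ and hence $\mu_\infty\le1/2$. Furthermore,
$$
\sum_{\mu_v>4\rho}\mu_v\le\frac1{4\rho}\sum_{v\in V}\mu_v^2=\frac14.
$$
Thus the elements $v\in V_f$ with $\mu_v\le4\rho$ have total weight at least $1/4$. Each of them satisfies $\nu_v\le72dX$, by \eqref{EqnWeight} if $v\ne0$, and trivially if $v=0$. It follows that
$$
\sum_{v\in V_f}\frac{\mu_v}{\nu_v^2}\ge\gamma:=\frac1{4(72dX)^2}.
$$
By item (ii) of Lemma \ref{LemmaPairs} the pair $(\gamma/2,2/\gamma)$ is admissible. Since $H\gamma\gg H^{1/3}$, Lemma \ref{LemmaTransfer} applies and it gives $\Reg(P_1,\dots,P_r)\gg H^r\gamma^{r+2}$, as required.
\end{proof}

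\begin{proof}[Proof of Theorem \ref{Thm3}] By Lemma \ref{LemmaBounded} we may assume $H\ge1$. Let
$$
X=H^{(r+3)/(4r+9)}
$$
and note that $1\le X\le H^{1/3}$. If $\rho>X/H$, then Lemma \ref{LemmaLarge} gives
$$
\Reg(P_1,\dots,P_r)\gg H^{r/3-2}X^{2r/3+2}=H^{(2r^2-r-12)/(4r+9)}.
$$
If $\rho\le X/H$, then Lemma \ref{LemmaSmall} gives
$$
\Reg(P_1,\dots,P_r)\gg H^rX^{-2r-4}=H^{(2r^2-r-12)/(4r+9)}.
$$
We conclude by \eqref{EqnHh}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Coro4}] For $r\ge3$ the exponent in Theorem \ref{Thm3} is positive. So the elliptic curves over $K$ of rank $r$ and regulator at most $B$ have bounded $h(E)$. In particular their minimal discriminants have bounded norm, and they all have good reduction outside a fixed finite set of primes. By Shafarevich's theorem (Theorem IX.6.1 in \cite{SilvermanAEC}) they form finitely many isomorphism classes over $K$.

For the second assertion, Hadamard's inequality and Theorem \ref{Thm3} with $r=3$ give
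$$
\hh(P_1)\hh(P_2)\hh(P_3)\ge\Reg(P_1,P_2,P_3)\gg h(E)^{1/7},
$$
and we take cube roots.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHP} P. Autissier, M. Hindry, F. Pazuki, \emph{Regulators of elliptic curves}. Int. Math. Res. Not. IMRN 2021, no. 7, 4976--4993.

\bibitem{David} S. David, \emph{Points de petite hauteur sur les courbes elliptiques}. J. Number Theory 64 (1997), no. 1, 104--129.

\bibitem{Elkies} N. Elkies, \emph{Points of low height on elliptic curves and surfaces I: Elliptic surfaces over $\mathbb{P}^1$ with small $d$}. Algorithmic number theory (ANTS-VII), Lecture Notes in Comput. Sci. 4076, Springer (2006), 287--301.

\bibitem{GaoGu} Z. Gao, K. Gu, \emph{Uniformity in rational torsion and small points on abelian varieties}. Preprint (2026), arXiv:2608.22285.

\bibitem{HS88} M. Hindry, J. Silverman, \emph{The canonical height and integral points on elliptic curves}. Invent. Math. 93 (1988), no. 2, 419--450.

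\bibitem{HS90} M. Hindry, J. Silverman, \emph{On Lehmer's conjecture for elliptic curves}. S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Progr. Math. 91, Birkh\"auser (1990), 103--116.

\bibitem{Lang} S. Lang, \emph{Elliptic curves: Diophantine analysis}. Grundlehren Math. Wiss. 231, Springer (1978).

\bibitem{LooperYap} N. Looper, J. W. Yap, \emph{Uniform boundedness of small points on abelian varieties over function fields}. Preprint (2026), arXiv:2603.23396.

\bibitem{Masser} D. Masser, \emph{Counting points of small height on elliptic curves}. Bull. Soc. Math. France 117 (1989), no. 2, 247--265.

\bibitem{Pazuki} F. Pazuki, \emph{Heights and regulators of number fields and elliptic curves}. Publ. Math. Besan\c{c}on Alg\`ebre Th\'eorie Nr. 2014, no. 2, 47--62.

\bibitem{Petsche} C. Petsche, \emph{Small rational points on elliptic curves over number fields}. New York J. Math. 12 (2006), 257--268.

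\bibitem{Silverman81} J. Silverman, \emph{Lower bound for the canonical height on elliptic curves}. Duke Math. J. 48 (1981), no. 3, 633--648.

\bibitem{SilvermanAT} J. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}. Grad. Texts in Math. 151, Springer (1994).

\bibitem{SilvermanAEC} J. Silverman, \emph{The arithmetic of elliptic curves}. Second edition. Grad. Texts in Math. 106, Springer (2009).

\bibitem{Tietavainen} A. Tiet\"av\"ainen, \emph{Bounds for binary codes just outside the Plotkin range}. Inform. and Control 47 (1980), no. 2, 85--93.

\end{thebibliography}

\end{document}
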